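\documentclass[a4paper, 10pt, reqno]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{La}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\liea}{\mathfrak{a}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Waff}{W_{\textnormal{aff}}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lin}{lin}

\begin{document}
\title{Dunkl theory for affine Weyl groups: the Plancherel theorem, the heat semigroup and the Dunkl kernel}
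\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We develop Dunkl theory for all affine Weyl groups and all non-negative multiplicities. The first part of the paper introduces Dunkl operators which involve every reflection of the group. They are equivariant and they commute. We determine their joint eigenfunctions and prove a Plancherel theorem with an explicit measure. The second part treats the heat semigroup. It is a Feller-Markov semigroup, its kernel is a positive mixture of Euclidean Gaussians, and this kernel is characterized by a first order system. It is therefore the Dunkl kernel of an affine Kac-Moody root system, and R\"osler's positivity theorem holds for it. The compact Heckman-Opdam heat kernel is recovered by the method of images and inherits the Gaussian representation.
\end{abstract}

\section{Introduction}

Dunkl theory modifies the partial derivatives on a Euclidean space by one divided difference for each reflection of a finite reflection group. Four facts make it a substitute for Fourier analysis. The operators are equivariant and commute (Dunkl \cite{Du89}). Their joint eigenfunction, the Dunkl kernel \cite{Op93}, satisfies a Plancherel theorem (de Jeu \cite{dJ}). The heat semigroup is Markovian, and its kernel is a Gaussian times the Dunkl kernel (R\"osler \cite{Ro98}; see also \cite{RV98}). Finally, the Dunkl kernel is the Laplace transform of a positive measure (R\"osler \cite{Ro99}). The last fact was recently established in the noncompact Heckman-Opdam setting by McSwiggen and Sahi \cite{MS}.

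The remaining irreducible discrete reflection groups of a Euclidean space are the affine Weyl groups $\Waff$. The analysis of $\Waff$-invariant functions is the compact Heckman-Opdam theory, which includes radial analysis on compact symmetric spaces. Its heat semigroup and Segal-Bargmann transform were studied by Remling and R\"osler \cite{RR}. Here the picture is less complete. The first order operators of Heckman \cite{He91} are equivariant but do not commute, while those of Cherednik \cite{Ch91} commute but are not equivariant. The heat kernel is given by an oscillating series, with no Dunkl kernel behind it.

Several pieces of an affine theory are known. Cherednik \cite{Ch95} used infinite sums over affine roots to prove the integrability of elliptic many-body systems. Chapon \cite{Chapon} constructed an affine Dunkl process of type $\widetilde A_1$ by a skew product; for diffusions inside an alcove see \cite{Demni}. Dunkl operators with a twist parameter appear in \cite{BFV}, and inverse square models with twisted boundary conditions in \cite{FK}. Sahi, Stokman and Venkateswaran \cite{SSV} introduced quasi-polynomial extensions of the nonsymmetric Macdonald polynomials. For compact Lie groups, Frenkel \cite{Fr} related the heat kernel to affine characters; see also Defosseux \cite{Defo}.

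In this paper we prove all four facts for every affine Weyl group and all multiplicities $m\ge0$. The point is to work on the whole Euclidean space $\liea$ instead of a torus. We show that the operators
\[
T_\xi f(x)=\partial_\xi f(x)+\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\ip{\alpha}{\xi}\sum_{n\in\ZZ}\frac{f(x)-f(s_{\alpha,n}x)}{\ip{\alpha}{x}+\pi n}
\]
are equivariant and commute (Theorem \ref{commute}). The operators of Cherednik are their one-sided limits at periodic functions, and those of Heckman are the averages of these limits. We diagonalize the $T_\xi$ explicitly (Theorems \ref{eigen} and \ref{plancherel}). Their joint spectrum consists of the Weyl chambers, pulled apart by the vector $\rho$, and the Plancherel density is a step function.

Our main results concern the associated heat kernel $H_t$. Let $\gamma_t$ be the Euclidean heat kernel. We prove that
\[
H_t(x,y)=\int_\liea\gamma_t(x-z)\,d\nu_t^y(z)\quad\text{with a positive measure }\nu^y_t
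\]
(Theorem \ref{positive}), and that $H_t(\cdot,y)$ is, up to a factor, the only solution in the Sobolev space $H^\infty(\liea)$ of
\[
2t\,T_\xi\psi(x)=\ip{y-x}{\xi}\,\psi(x)\qquad(\xi\in\liea)
\]
(Theorem \ref{kernel}). After conjugation by a Gaussian this is the Dunkl eigenvalue problem of an affine Kac-Moody root system, and the first formula is the positivity of its intertwining operator. The heat kernel of \cite{RR} is the sum of $H_t(x,gy)$ over $g\in\Waff$. Hence it is a mixture of Gaussians as well, and satisfies the matrix Harnack inequality and a bound in the complex domain with the Euclidean constants (Theorem \ref{images}, Corollary \ref{harnack}). We also obtain the affine Dunkl process in every type. At low frequencies it coincides exactly with a L\'evy process, the sum of a Brownian motion and Cauchy processes along the roots (Theorem \ref{levy}).

The proofs adapt three known techniques. Commutativity is deduced from triangularity and symmetry, as in \cite{He97}. The recursion for the eigenfunctions is a form of the intertwiner method of \cite{Op95}, \cite{Sahi}; the eigenfunctions themselves are trigonometric counterparts of the quasi-polynomials in \cite{SSV}. For positivity we follow R\"osler's idea \cite{Ro99} of applying a minimum principle after conjugation with the Euclidean heat semigroup.

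The paper is arranged as follows. Section \ref{sec_fund} fixes notation. Sections \ref{sec_op} and \ref{sec_tr} deal with the operators and their spectral decomposition. Section \ref{sec_heat} is about the heat equation, and Section \ref{sec_SB} about the Segal-Bargmann transform and the Dunkl kernel.

\section{Fundamentals of Trigonometric Dunkl Theory}\label{sec_fund}

We use the normalization of \cite{RR}; background can be found in \cite{HS94}, \cite{Op95}. Let $\Sigma$ be a root system which spans the $q$-dimensional Euclidean space $\liea$. It may be reducible or non-reduced. We denote by $\Sigma_0$ the set of indivisible roots, by $\Sigma^+$ a positive subsystem with open chamber $\liea^+$, and by $W$, $Q$, $Q^\vee$ the Weyl group, the root lattice and the coroot lattice. Put $\Sigma_0^+=\Sigma_0\cap\Sigma^+$ and
\[
\alpha^\vee=\frac{2\alpha}{|\alpha|^2},\qquad \eta_\alpha=\frac{\ip{\eta}{\alpha}}{|\alpha|^2},\qquad e_\eta(x)=e^{i\ip{\eta}{x}}.
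\]
The inner product is extended bilinearly to $\liea_\CC$. The function $e_\eta$ is $\pi Q^\vee$-periodic exactly if $\eta$ lies in the lattice
\[
\Lambda=\{\eta\in\liea:\eta_\alpha\in\ZZ\text{ for all }\alpha\in\Sigma\}\supset 2Q .
\]
A \emph{trigonometric polynomial} is a finite linear combination of functions $e_\eta$ with arbitrary $\eta\in\liea$.

Throughout, $m:\Sigma\to[0,\infty)$ is $W$-invariant, and $m_{2\alpha}=0$ if $2\alpha\notin\Sigma$. Let
\[
\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha\in\overline{\liea^+},\qquad
w_m(x)=\prod_{\alpha\in\Sigma^+}|2\sin\ip{\alpha}{x}|^{m_\alpha}.
\]
The weight $w_m$ is continuous and invariant under $\Waff=\pi Q^\vee\rtimes W$. This group has the alcove $A_0=\{x:0\le\ip{\alpha}{x}\le\pi\text{ for all }\alpha\in\Sigma^+\}$ as a fundamental domain.

The $\Waff$-invariant trigonometric polynomials have a basis of Jacobi polynomials $R_\lambda$, indexed by the dominant $\lambda\in\Lambda$. They are orthogonal in $L^2(A_0,w_m)$, and
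\begin{equation}\label{jacobi}
L_mR_\lambda=-\ip{\lambda}{\lambda+2\rho}R_\lambda,\qquad
L_m=\Delta+\sum_{\alpha\in\Sigma^+}m_\alpha\cot\ip{\alpha}{x}\,\partial_\alpha .
\end{equation}
By \cite[Section 3]{RR}, the \emph{compact Heckman-Opdam heat kernel}
\[
\Gamma_m(x,y,t)=\sum_\lambda e^{-t\ip{\lambda}{\lambda+2\rho}}\frac{R_\lambda(x)R_\lambda(-y)}{\|R_\lambda\|^2_{L^2(A_0,w_m)}}
\]
is symmetric and entire in $(x,y)$, and it is $\Waff$-invariant in each variable.

We call $\eta\in\liea$ \emph{regular} if $\eta_\alpha\notin\ZZ$ for all $\alpha\in\Sigma_0$, and hence for all $\alpha\in\Sigma$. The regular set is stable under $W$, under $-1$ and under translation by $\Lambda$. Its connected components are called \emph{cells}. Each cell lies in one Weyl chamber. We put
\[
\theta_\eta=|\eta|^2+\sum_{\alpha\in\Sigma^+}m_\alpha|\ip{\alpha}{\eta}|,\qquad
\widetilde\eta=\eta+\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\sgn(\eta_\alpha)\,\alpha .
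\]
On the chamber $g\liea^+$, $g\in W$, we have $\widetilde\eta=\eta+g\rho\in g\liea^+$. So $\eta\mapsto\widetilde\eta$ is injective on the regular set, and there
\begin{equation}\label{theta}
\theta_\eta=|\widetilde\eta|^2-|\rho|^2 .
\end{equation}
Finally, we write $\zeta\prec\eta$ if $\zeta\in\eta+2Q$, $|\zeta|<|\eta|$, and $\zeta$ lies in the convex hull of $W\eta$. This relation is transitive, and $U_\eta=\lin\{e_\zeta:\zeta\preceq\eta\}$ is finite-dimensional.

\section{Dunkl operators for the affine Weyl group}\label{sec_op}

For $a=(\alpha,n)\in\Sigma\times\ZZ$ let $a(x)=\ip{\alpha}{x}+\pi n$ and $s_ax=x-a(x)\alpha^\vee$. The $s_a$ are the reflections in $\Waff$. For smooth $f$, the functions
\[
D_af=\frac{f-f\circ s_a}{a},\qquad
\delta_af=\frac{\partial_\alpha f}{a}-\frac{|\alpha|^2}{2}\,\frac{f-f\circ s_a}{a^2}
\]
extend smoothly across the mirror $a=0$. From now on, $\sum_n$ means $\lim_{N\to\infty}\sum_{|n|\le N}$.

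\begin{Def}
The \emph{affine Dunkl operators} and the \emph{affine Dunkl Laplacian} are
\[
T_\xi=\partial_\xi+\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\ip{\alpha}{\xi}\sum_nD_{(\alpha,n)}\quad(\xi\in\liea),\qquad
L=\Delta+\sum_{\alpha\in\Sigma^+}m_\alpha\sum_n\delta_{(\alpha,n)} .
\]
\end{Def}

We write $T_j$, $x_j$ for the components in an orthonormal basis of $\liea$. The operators commute with complex conjugation and do not depend on $\Sigma^+$. An element $g\in\Waff$ with linear part $g_0$ permutes the affine roots and shifts $n$ by bounded amounts. Thus, on bounded smooth functions for which the series converge,
\begin{equation}\label{equiv}
gT_\xi g^{-1}=T_{g_0\xi},\qquad gLg^{-1}=L .
\end{equation}
Since $\sum_n(u+\pi n)^{-1}=\cot u$, we have $L=L_m$ on $\Waff$-invariant functions.

\begin{Rem}
This setting contains every irreducible affine Weyl group with every invariant non-negative multiplicity on its mirrors. Except in types $\widetilde A_1$ and $\widetilde C_q$, the classes of reflections are distinguished by root length. In those two types take $\Sigma=BC_q$, with short roots $\pm\varepsilon_j$. The mirrors $x_j\in\pi\ZZ$ then carry the multiplicity $m_{\varepsilon_j}+m_{2\varepsilon_j}$, and the mirrors $x_j\in\frac\pi2+\pi\ZZ$ carry $m_{2\varepsilon_j}$. A shift of the origin interchanges these two classes.
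\end{Rem}

Let $\chi$ be the Heaviside function with $\chi(0)=\frac12$.

\begin{La}\label{expo}
For all $\eta\in\liea$ the series converge pointwise on $e_\eta$, and
\begin{align}
T_\xi e_\eta&=i\ip{\eta}{\xi}e_\eta+i\sum_{\alpha\in\Sigma^+}m_\alpha\ip{\alpha}{\xi}\sum_{j\in\ZZ}\bigl(\chi(\eta_\alpha-j)-\chi(-j)\bigr)e_{\eta-2j\alpha},\label{Te}\\
Le_\eta&=-\theta_\eta e_\eta-2\sum_{\alpha\in\Sigma}m_\alpha|\alpha|^2\sum_{0<j<\eta_\alpha}(\eta_\alpha-j)\,e_{\eta-2j\alpha}.\label{Le}
\end{align}
Thus $L$ is triangular for $\prec$, with diagonal entries $-\theta_\eta$. On regular exponentials $T_\xi$ is triangular too, with diagonal entries $i\ip{\widetilde\eta}{\xi}$.
\end{La}

\begin{proof}
Let $a=(\alpha,n)$ and $s=\eta_\alpha$. Then $e_\eta\circ s_a=e^{-2isa}e_\eta$, and Taylor's formula gives
\begin{equation}\label{strings}
D_ae_\eta=2i\int_0^se^{-2\pi in\tau}e_{\eta-2\tau\alpha}\,d\tau,\quad
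\delta_ae_\eta=-2|\alpha|^2\int_0^s(s-\tau)e^{-2\pi in\tau}e_{\eta-2\tau\alpha}\,d\tau .
\end{equation}
By Dirichlet's theorem, every $h\in C^1(\RR)$ satisfies
\begin{equation}\label{dirichlet}
\sum_n\int_0^se^{-2\pi in\tau}h(\tau)\,d\tau=\sum_{j\in\ZZ}\bigl(\chi(s-j)-\chi(-j)\bigr)h(j).
\end{equation}
This proves both formulas. If $j$ is strictly between $0$ and $\eta_\alpha$, then $\eta-2j\alpha$ is an interior point of the segment from $\eta$ to $s_\alpha\eta$. Hence $\eta-2j\alpha\prec\eta$.
\end{proof}

Let $\D=H^\infty(\liea)$ be the Fr\'echet space of the functions
\begin{equation}\label{fourier}
f=\int_\liea\varphi(\eta)e_\eta\,d\eta\quad\text{with }(1+|\eta|)^N\varphi\in L^2(\liea)\text{ for all }N .
\end{equation}
Let $\B_R\subset\D$ be the subspace on which $\varphi$ is supported in $\{|\eta|\le R\}$, and let $\B=\bigcup_R\B_R$. Both $\B$ and $C_c^\infty(\liea)$ are dense in $\D$. Since $w_m$ is bounded, $\D$ embeds continuously and densely into $L^2(\liea,w_m)$.

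\begin{La}\label{symm}
For $f\in\D$ the series converge pointwise, and $T_\xi$, $L$ may be applied under the integral \eqref{fourier}. These operators are continuous on $\D$ and preserve each $\B_R$. In $L^2(\liea,w_m)$, the operator $T_\xi$ is skew-symmetric on $\D$ and $L$ is symmetric on $\D$.
\end{La}

\begin{proof}
The integral of $\sum_{|n|\le N}e^{-2\pi in\tau}$ over $[0,s]$ is $s+O(1)$, uniformly in $N$. Integrating by parts in \eqref{strings}, we see that for fixed $x$ the partial sums are bounded by a polynomial in $|\eta|$. So dominated convergence gives the first claim.

The term of index $(\alpha,j)$, $j\neq0$, in \eqref{Te} or \eqref{Le} translates the frequency $\eta$ to $\zeta=\eta-2j\alpha$ and has a coefficient $O(1+|\eta|)$. It occurs only if $|\zeta|\le|\eta|$ and $|j||\alpha|\le|\eta|$. Its norm as a map of Sobolev spaces $H^{N+3}\to H^N$ is therefore $O(j^{-2})$. This proves continuity and the invariance of $\B_R$.

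It suffices to check the symmetry for $f,h\in C_c^\infty(\liea)$. If $m_\alpha>0$, then $w_m/|a|$ is locally integrable for all $a=(\alpha,n)$. Moreover $w_m\in W^{1,1}_{\rm loc}$, with $\partial_\xi w_m=\sum_{\alpha\in\Sigma^+}m_\alpha\ip{\alpha}{\xi}\cot\ip{\alpha}{x}\,w_m$. Off the mirrors,
\[
T_\xi f=\Bigl(\partial_\xi+\frac{\partial_\xi w_m}{2w_m}\Bigr)f-\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\ip{\alpha}{\xi}\sum_n\frac{f\circ s_a}{a}.
\]
The first operator is skew-symmetric by integration by parts. Only finitely many of the other terms meet the support of $h$. Each of them is skew-symmetric, because $s_a$ preserves $w_m\,dx$ and changes the sign of $a$. In the same way,
\begin{multline*}
\int(Lf)\,\overline h\,w_m\,dx=-\int\ip{\nabla f}{\nabla\overline h}\,w_m\,dx\\
-\frac14\sum_{\alpha\in\Sigma^+}m_\alpha|\alpha|^2\sum_n\int D_af\,\overline{D_ah}\,w_m\,dx,
\end{multline*}
where the terms of the series are $O(n^{-2})$.
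\end{proof}

For $\kappa\in\liea$ let $\T_\kappa=\lin\{e_\eta:\eta\in\kappa+\Lambda\}$. We give this space the inner product
\[
(h_1,h_2)=\text{mean value of }h_1\overline{h_2}\,w_m\text{ over }\liea/\pi Q^\vee .
\]
For $f\in\B$ as in \eqref{fourier}, put $f_\kappa=\sum_{\eta\in\kappa+\Lambda}\varphi(\eta)e_\eta\in\T_\kappa$. Then we have the Floquet decomposition
\begin{equation}\label{floquet}
\int_\liea f\,\overline h\,w_m\,dx=(2\pi)^q\int_{\liea/\Lambda}(f_\kappa,h_\kappa)\,d\kappa\qquad(f,h\in\B).
\end{equation}
Indeed, with $e_\lambda$, $\lambda\in\Lambda$, in place of $w_m$ this is Parseval's formula, and $w_m$ is a uniform limit of linear combinations of such functions. By Lemma \ref{symm}, $(T_\xi f)_\kappa=T_\xi f_\kappa$ and $(Lf)_\kappa=Lf_\kappa$ for almost all $\kappa$.

\begin{La}\label{fibre}
For regular $\kappa$, the operator $T_\xi$ is skew-symmetric on $\T_\kappa$ and $L$ is symmetric on $\T_\kappa$.
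\end{La}

\begin{proof}
Fix $\lambda\in\Lambda$. The function $S(\eta)=(T_\xi e_\eta,e_{\eta+\lambda})+(e_\eta,T_\xi e_{\eta+\lambda})$ is continuous on the regular set. Take $f,h\in\B$ whose densities $\varphi,\psi$ in \eqref{fourier} are supported in small balls about $\eta_0$ and $\eta_0+\lambda$, where $\eta_0$ is regular. Lemma \ref{symm} and \eqref{floquet} give $\int\varphi(\eta)\overline{\psi(\eta+\lambda)}S(\eta)\,d\eta=0$. Hence $S(\eta_0)=0$. The argument for $L$ is the same.
\end{proof}

\begin{Thm}\label{commute}
On $\D$, and on $\T_\kappa$ for every regular $\kappa$,
\[
T_\xi T_{\xi'}=T_{\xi'}T_\xi\qquad\text{and}\qquad\sum_{j=1}^qT_j^2=L-|\rho|^2 .
\]
\end{Thm}

\begin{proof}
Let $\eta$ be regular. By Lemma \ref{expo} and \eqref{theta}, the operators $[T_\xi,T_{\xi'}]$ and $\sum_jT_j^2-L+|\rho|^2$ are strictly triangular on $U_\eta$, hence nilpotent. By Lemma \ref{fibre}, the first is skew-symmetric and the second is symmetric. So both vanish. The identities on $\B$ follow fibre by fibre, and those on $\D$ by continuity.
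\end{proof}

\begin{Rem}
The frequencies of periodic functions are not regular, and there commutativity is lost. On $\T_0$ we have
\[
T_\xi=\partial_\xi+\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\ip{\alpha}{\xi}\cot\ip{\alpha}{x}\,(1-s_\alpha),
\]
which is Heckman's operator \cite{He91}. If instead $\eta$ approaches $\lambda\in\Lambda$ from $\lambda-\liea^+$, the coefficient $\chi(\eta_\alpha-j)$ in \eqref{Te} tends to $1_{\{j<\lambda_\alpha\}}$. The limit is $i$ times Cherednik's operator
\[
\partial_\xi+\sum_{\alpha\in\Sigma^+}m_\alpha\ip{\alpha}{\xi}\frac{1-s_\alpha}{1-e^{-2\alpha}}-\ip{\rho}{\xi},
\]
written in the variable $ix$. The other chambers give Cherednik's operators for the other positive subsystems, and Heckman's operator is the average of these $|W|$ limits.
\end{Rem}

\section{The affine Dunkl transform}\label{sec_tr}

Let $\mu$ be regular. The commuting skew-symmetric operators $T_\xi$ are triangular on $U_\mu$, and their joint eigenvalues $i\widetilde\zeta$, $\zeta\preceq\mu$, are distinct. Hence there is a unique $P_\mu\in e_\mu+\lin\{e_\zeta:\zeta\prec\mu\}$ with
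\[
T_\xi P_\mu=i\ip{\widetilde\mu}{\xi}P_\mu\quad(\xi\in\liea),\qquad LP_\mu=-\theta_\mu P_\mu .
\]
For regular $\kappa$, the $P_\mu$ with $\mu\in\kappa+\Lambda$ form an orthogonal basis of $\T_\kappa$, and all joint eigenspaces in $\T_\kappa$ are one-dimensional.

Suppose that $\mu,\mu'$ lie in the same cell. The coefficients $\chi(\cdot)$ in \eqref{Te} are then the same for $\mu+\lambda$ and $\mu'+\lambda$, for each $\lambda\in\Lambda$. Therefore
\begin{equation}\label{gauge}
e_{\mu-\mu'}\,T_\xi\,e_{\mu'-\mu}=T_\xi+i\ip{\mu'-\mu}{\xi}\ \text{ on }\T_\mu,\qquad P_{\mu'}=e_{\mu'-\mu}P_\mu .
\end{equation}
It remains to find out what happens at the wall of a cell. For $\alpha\in\Sigma_0$ and $n\in\ZZ$ put
\[
k_{\alpha,n}=\begin{cases}\frac12m_\alpha,&n\text{ odd},\\ \frac12m_\alpha+m_{2\alpha},&n\text{ even},\end{cases}
\qquad\text{and}\qquad r_*=\frac1{(1,1)} .
\]

\begin{Thm}\label{eigen}
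Let $\mu$ be regular. Then $P_\mu(0)\ne0$, and $E_\mu=P_\mu/P_\mu(0)$ has the following properties.
\begin{enumerate}
\item[\rm(a)] $E_\mu$ is a convex combination of the $e_\zeta$ with $\zeta\preceq\mu$. In particular, $|E_\mu(z)|\le e^{|\mu||\operatorname{Im}z|}$ on $\liea_\CC$.
\item[\rm(b)] $E_{g\mu}(gx)=E_\mu(x)$ for $g\in W$, and $E_{-\mu}(x)=\overline{E_\mu(x)}=E_\mu(-x)$ for $x\in\liea$.
\item[\rm(c)] The function $r(\mu)=1/(E_\mu,E_\mu)$ is even, $W$-invariant and of polynomial growth. For $\mu\in\liea^+$,
\begin{equation}\label{density}
r(\mu)=r_*\prod_{\alpha\in\Sigma_0^+}\ \prod_{\substack{n\in\ZZ\\0<n<\mu_\alpha}}\frac{n+\rho_\alpha+k_{\alpha,n}}{n+\rho_\alpha-k_{\alpha,n}} .
\end{equation}
\item[\rm(d)] If $\mu$ lies in $\Omega=\{\eta:|\eta_\alpha|<1\text{ for all }\alpha\in\Sigma\}$, then $E_\mu=e_\mu$ and $r(\mu)=r_*$.
\end{enumeratea}
\end{Thm}

\begin{proof}
Part (d) is read off from \eqref{Te}. By \eqref{equiv} we may assume $\mu\in\liea^+$ in (a) and (c). We use induction over the cells in $\liea^+$, starting from the one in $\Omega$.

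Let $C^-,C^+\subset\liea^+$ be adjacent cells, separated by the hyperplane $\{\eta_\alpha=n\}$ with $\alpha\in\Sigma_0^+$ and $n\ge1$. Let $C^+$ be on the side $\eta_\alpha>n$, and assume (a) on $C^-$. Choose $\eta$ in the relative interior of the common facet, and let $\mathcal U=\lin\{e_\zeta:\zeta\in\eta+2Q\}$. For $\zeta\in\eta+2Q$ we have $\zeta_\beta\notin\ZZ$ for all roots $\beta$ not proportional to $\alpha$, while $\zeta_\alpha\in\ZZ$. If $2\alpha\in\Sigma$, then also $\zeta_\alpha\equiv n\bmod2$. The reflection $s=s_\alpha$ acts unitarily on $\mathcal U$, because $s\eta=\eta-2n\alpha$.

Define operators on $\mathcal U$ by $T^\pm_\xi e_\zeta=\lim_{\epsilon\downarrow0}T_\xi e_{\zeta\pm\epsilon\alpha}$. By \eqref{gauge} they are skew-symmetric and have one-dimensional joint eigenspaces. For $\mu^\pm\in C^\pm$, the eigenspace of $T^\pm$ for the eigenvalue $i\omega$, $\omega=\eta+\rho$, is spanned by $e_{\eta-\mu^\pm}P_{\mu^\pm}$. The only terms in \eqref{Te} which jump are those of $\alpha$ with $j=\zeta_\alpha$, and those of $2\alpha$ with $j=\zeta_\alpha/2$ when $n$ is even. Both have the frequency $s\zeta$. Together with \eqref{equiv}, this gives
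\[
T^+_\xi=T^-_\xi+2ik_{\alpha,n}\ip{\alpha}{\xi}\,s,\qquad T^+_\xi s=sT^-_{s\xi}.
\]
Put $E^-=e_{\eta-\mu^-}E_{\mu^-}$. The second relation shows that $sE^-$ is an eigenfunction of $T^+$ for the eigenvalue $is\omega=i(\omega-2\omega_\alpha\alpha)$. Here $\omega_\alpha=n+\rho_\alpha>0$. For real $b$ it follows that
\[
\bigl(T^+_\xi-i\ip{\omega}{\xi}\bigr)(E^-+b\,sE^-)=2i\,(k_{\alpha,n}-b\,\omega_\alpha)\ip{\alpha}{\xi}\,sE^- .
\]
Take $b=k_{\alpha,n}/(n+\rho_\alpha)\ge0$. Then $E^-+b\,sE^-$ is an eigenfunction of $T^+$ for $i\omega$, with the value $1+b$ at the origin. Hence $P_{\mu^+}(0)\ne0$, and $E^+=e_{\eta-\mu^+}E_{\mu^+}$ satisfies
\begin{equation}\label{cross}
E^+=\frac{E^-+b\,sE^-}{1+b}.
\end{equation}
This proves (a) on $C^+$.

Since $s\omega\ne\omega$, the functions $E^+$ and $sE^-$ are orthogonal. Taking norms in $E^-=(1+b)E^+-b\,sE^-$, we obtain
\[
(E^+,E^+)=\frac{1-b}{1+b}\,(E^-,E^-).
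\]
In particular $b<1$. A generic segment from $\Omega\cap\liea^+$ to the cell of $\mu$ crosses each hyperplane $\{\eta_\alpha=n\}$ with $\alpha\in\Sigma_0^+$ and $0<n<\mu_\alpha$ once, in the increasing direction, and it crosses no other wall. This completes the induction and gives \eqref{density}. The factors there are $1+O(1/n)$, so $r$ grows polynomially. Part (b) and the symmetries of $r$ follow from \eqref{equiv}, from the reality of $T_\xi$ and from (a).
\end{proof}

\begin{Ex}
Let $\Sigma=\{\pm1\}\subset\RR$ and $m=2k$. For $n<\mu<n+1$ with $n\ge0$, the recursion \eqref{cross} gives
\[
E_\mu(x)=\sum_{j=0}^n\binom nj\frac{(k+1)_{n-j}(k)_j}{(2k+1)_n}\,e^{i(\mu-2j)x},\qquad r(\mu)=r_*\frac{(2k+1)_n}{n!}.
\]
\end{Ex}

\begin{Def}
The \emph{affine Dunkl transform} of $f\in L^1(\liea,w_m)$ and the \emph{Plancherel measure} are
\[
\widehat f(\mu)=\int_\liea f(x)E_\mu(-x)w_m(x)\,dx,\qquad d\sigma(\mu)=(2\pi)^{-q}r(\mu)\,d\mu .
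\]
\end{Def}

\begin{Thm}\label{plancherel}
The affine Dunkl transform extends from $L^1\cap L^2(\liea,w_m)$ to a unitary isomorphism $L^2(\liea,w_m)\to L^2(\liea,\sigma)$. It maps $\B_R$ onto the functions supported in $\{|\mu|\le R\}$, and
\begin{equation}\label{inversion}
f=\int_\liea\widehat f(\mu)E_\mu\,d\sigma(\mu)\qquad(f\in\B).
\end{equation}
On $C_c^\infty(\liea)$, the operators $T_\xi$ are essentially skew-adjoint and $L$ is essentially self-adjoint. Their closures are transformed into multiplication by $i\ip{\widetilde\mu}{\xi}$ and $-\theta_\mu$. The joint spectrum of the operators $-iT_\xi$ is absolutely continuous, simple, and equal to $\bigcup_{g\in W}g\bigl(\rho+\overline{\liea^+}\bigr)$.
\end{Thm}

\begin{proof}
For $\psi\in L^2(\sigma)$ supported in $\{|\mu|\le R\}$, put $J\psi=\int\psi(\mu)E_\mu\,d\sigma(\mu)$. The ball meets only finitely many cells. So \eqref{gauge} and triangularity show that $J\psi\in\B_R$, with
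\[
(J\psi)_\kappa=(2\pi)^{-q}\sum_{\mu\in\kappa+\Lambda}\psi(\mu)r(\mu)E_\mu .
\]
Conversely, $e_\eta$ is a linear combination of the $E_\mu$ with $\mu\preceq\eta$, and the coefficients are constant on each cell. Hence every element of $\B_R$ arises in this way. By \eqref{floquet} and orthogonality, $\|J\psi\|^2=\int|\psi|^2\,d\sigma$. Since $\B$ is dense, $J$ extends to a unitary map $L^2(\sigma)\to L^2(\liea,w_m)$. By Fubini's theorem, $J^*f=\widehat f$ for $f\in L^1\cap L^2$.

On $\B$ the operators correspond to the stated multipliers, and compactly supported functions form a core for these. By Lemma \ref{symm}, the closures taken from $\B$, from $\D$ and from $C_c^\infty(\liea)$ agree. The last claim holds because $\mu\mapsto\widetilde\mu$ is injective and is a translation on each chamber.
\end{proof}

\section{The heat equation}\label{sec_heat}

\begin{Def}
The \emph{affine Dunkl heat kernel} is
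\[
H_t(x,y)=\int_\liea e^{-t\theta_\mu}E_\mu(x)E_\mu(-y)\,d\sigma(\mu)\qquad(x,y\in\liea_\CC,\ t>0).
\]
\end{Def}

By Theorem \ref{eigen}, $H_t$ is entire and symmetric. It is real and bounded on $\liea\times\liea$, and $H_t(gx,gy)=H_t(x,y)$ for $g\in\Waff$. By Theorem \ref{plancherel},
\begin{equation}\label{semigroup}
e^{tL}f(x)=\int_\liea H_t(x,y)f(y)w_m(y)\,dy\qquad(f\in L^2(\liea,w_m)).
\end{equation}

On trigonometric polynomials we define $e^{tL}$ and $e^{t\Delta}$ for all real $t$ by their power series, which act in the finite-dimensional spaces $U_\eta$. Put
\[
\Phi_t(\eta,x)=(e^{tL}e_\eta)(x),\qquad V_t=e^{-t\Delta}e^{tL}.
\]
Unlike those in \eqref{Te}, the coefficients in \eqref{Le} are continuous in $\eta$. So $L^ne_\eta=\sum_{\lambda\in2Q}c_{n,\lambda}(\eta)e_{\eta+\lambda}$ with continuous $c_{n,\lambda}$. They vanish unless $|\eta+\lambda|\le|\eta|$, and $\sum_\lambda|c_{n,\lambda}(\eta)|\le C_R^n$ for $|\eta|\le R$. It follows that $\Phi_t(\eta,x)$ and $V_te_\eta(x)$ are continuous in $(\eta,x)$. For $f\in\B$ as in \eqref{fourier}, the power series of $e^{tL}f$ converges in $\B_R$ for some $R$, and
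\begin{equation}\label{Phi}
e^{tL}f=\int\varphi(\eta)\Phi_t(\eta,\cdot)\,d\eta=\int e^{-t\theta_\mu}\widehat f(\mu)E_\mu\,d\sigma(\mu)\qquad(t\in\RR).
\end{equation}

We shall prove that $V_t$ is a Markov operator for $t>0$. Write $\gamma_t(x)=(4\pi t)^{-q/2}e^{-|x|^2/4t}$. For $a=(\alpha,n)$, use coordinates $x=(x',u)$, where $x'$ is the projection onto the mirror $a=0$ and $u=a(x)/|\alpha|$. Define
\[
\Pi^a_tf(x',u)=\frac1{4t}\int_{|v|>|u|}f(x',v)\,\bigl(|v|+u\sgn v\bigr)\,e^{-(v^2-u^2)/4t}\,dv .
\]
The kernel is non-negative and has mass one, and $\Pi_t^a$ preserves bounded continuous functions. The following identity is an explicit form of the rank one step in \cite{Ro99}.

\begin{La}\label{onemirror}
For bounded continuous $f$ and $t>0$,
\[
\delta_a(\gamma_t*f)=\frac1{2t}\,\gamma_t*(\Pi^a_tf-f).
\]
\end{La}

\begin{proof}
The Gaussian factorizes, and $\delta_a$ and $\Pi^a_t$ act on $u$ only. So we may assume $q=1$, with
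\[
\delta_af(u)=\frac{f'(u)}u-\frac{f(u)-f(-u)}{2u^2}.
\]
By Fubini's theorem, $\gamma_t*\Pi^a_tf(u)=\int K(u,v)f(v)\,dv$, where
\begin{align*}
K(u,v)&=\frac{\gamma_t(u-v)}{4t}\int_{-v}^v(v+z)\,e^{u(z-v)/2t}\,dz\\
&=\gamma_t(u-v)\Bigl(\frac vu-\frac{t\,(1-e^{-uv/t})}{u^2}\Bigr).
\end{align*}
Now $\partial_u\gamma_t(u-v)=\frac{v-u}{2t}\gamma_t(u-v)$ and $\gamma_t(-u-v)=e^{-uv/t}\gamma_t(u-v)$. Therefore $\frac1{2t}\bigl(K(u,v)-\gamma_t(u-v)\bigr)$ equals $\delta_a$ applied to $u\mapsto\gamma_t(u-v)$.
\end{proof}

\begin{Prop}\label{markov}
For $t>0$ there is a Markov kernel $V_t(z,dy)$ on $\liea$ such that $V_te_\eta(z)=\int e_\eta(y)\,V_t(z,dy)$ for all $\eta,z\in\liea$.
\end{Prop}

\begin{proof}
Let $G_t=e^{-t\Delta}(L-\Delta)e^{t\Delta}$ on trigonometric polynomials, so that $\partial_tV_t=G_tV_t$. We claim that, pointwise,
\begin{equation}\label{generator}
G_tf=\frac1{2t}\sum_{\alpha\in\Sigma^+}m_\alpha\sum_n\bigl(\Pi_t^{(\alpha,n)}f-f\bigr).
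\end{equation}
It suffices to take $f=e_\eta$. With $a=(\alpha,n)$ and $s=\eta_\alpha$, consider the bounded continuous function
\[
F_a=-2|\alpha|^2\int_0^s(s-\tau)\,e^{-2\pi in\tau}\,e^{t(|\eta-2\tau\alpha|^2-|\eta|^2)}\,e_{\eta-2\tau\alpha}\,d\tau .
\]
By \eqref{strings}, $\gamma_t*F_a=\delta_a(\gamma_t*e_\eta)$. Convolution with $\gamma_t$ is injective on bounded continuous functions, so Lemma \ref{onemirror} gives $F_a=(\Pi^a_te_\eta-e_\eta)/2t$. On the other hand, \eqref{dirichlet} and \eqref{Le} show that $\sum_{\alpha\in\Sigma^+}m_\alpha\sum_nF_a=G_te_\eta$. This proves \eqref{generator}. In particular, $G_tf(x)\ge0$ at every global minimum $x$ of a real trigonometric polynomial $f$.

Now let $f\ge0$ be a trigonometric polynomial with frequencies in $\frac1N\Lambda$ for some integer $N\geq1$. Then $h(t,x)=V_tf(x)$ is real and smooth, and it is $N\pi Q^\vee$-periodic in $x$. For $\epsilon>0$, the function $h+\epsilon t$ attains its minimum over $[0,t_0]\times\liea$. At a minimum with $t>0$ we would have
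\[
0\ge\partial_th+\epsilon=G_th+\epsilon>0 .
\]
So the minimum is attained at $t=0$, and letting $\epsilon\to0$ gives $V_tf\ge0$.

Apply this to $f=|\sum_jc_je_{\eta_j}|^2$ with $\eta_j\in\mathbb Q\Lambda$. It shows that $\eta\mapsto V_te_\eta(z)$ is positive definite on the dense subgroup $\mathbb Q\Lambda$, and by continuity on $\liea$. Its value at $\eta=0$ is $1$. Bochner's theorem yields the probability measure $V_t(z,\cdot)$. It depends weakly continuously on $z$ by L\'evy's continuity theorem.
\end{proof}

We now write $V_tf(z)=\int f(y)\,V_t(z,dy)$, and we define $e^{tL}f$ by \eqref{semigroup} whenever the integral converges.

\begin{Thm}\label{positive}
Let $t>0$.
\begin{enumerate}
\item[\rm(a)] For every $y\in\liea$ there is a unique positive measure $\nu^y_t$ on $\liea$ with
\begin{equation}\label{mixture}
H_t(x,y)=\int_\liea\gamma_t(x-z)\,d\nu^y_t(z)\qquad(x\in\liea).
\end{equation}
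Moreover, $H_t>0$ on $\liea\times\liea$.
\item[\rm(b)] $H_t(x,y)w_m(y)\,dy$ is a probability measure with Fourier transform $\Phi_t(\cdot,x)$, and $e^{tL}f=\gamma_t*V_tf$ for all bounded measurable $f$.
\item[\rm(c)] $(e^{tL})_{t\ge0}$ is a Feller-Markov semigroup on $C_0(\liea)$. Its generator is the closure of $L|_\B$.
\end{enumerate}
\end{Thm}

\begin{proof}
The probability measure $M_x(dy)=\int\gamma_t(x-z)V_t(z,dy)\,dz$ satisfies
\[
\int e_\eta\,dM_x=e^{t\Delta}V_te_\eta(x)=\Phi_t(\eta,x).
\]
Let $\B^\infty$ be the space of functions \eqref{fourier} with $\varphi\in C_c^\infty(\liea)$. By \eqref{Phi} and \eqref{semigroup}, the tempered distributions $M_x$ and $H_t(x,y)w_m(y)\,dy$ agree on $\B^\infty$. This space is dense in the Schwartz space, so they are equal. This proves (b).

For (a), choose $f_j\in C_c(\liea)$ with $f_j\ge0$ and $\int f_jw_m\,dx=1$, whose supports shrink to $y$. Then
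\[
\gamma_t*V_tf_j(x)=e^{tL}f_j(x)\longrightarrow H_t(x,y),
\]
and the left side is bounded uniformly in $x$ and $j$. Hence the positive measures $V_tf_j(z)\,dz$ have uniformly bounded mass on all unit balls. A subsequence converges vaguely to some $\nu^y_t$, and the uniform bound allows us to pass to the limit against Gaussians. This gives \eqref{mixture}. The measure is unique, because $e^{|x|^2/4t}H_t(x,y)$ is a constant multiple of the Laplace transform of $e^{-|z|^2/4t}\nu_t^y$ at $x/2t$. It is non-zero, because $H_t(y,y)\ge\int_\Omega e^{-t\theta_\mu}\,d\sigma(\mu)>0$. Thus $H_t>0$.

Finally, $\B$ is dense in $C_0(\liea)$ and invariant under the contractions $e^{tL}$. By \eqref{Phi}, the semigroup law holds on $\B$, and $t^{-1}(e^{tL}f-f)\to Lf$ uniformly for $f\in\B$. A dense invariant subspace of the domain is a core \cite[Chapter 1]{EK86}, so (c) follows.
\end{proof}

We return to the alcove.

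\begin{Thm}\label{images}
For all $x,y\in\liea$ and $t>0$,
\[
\Gamma_m(x,y,t)=\sum_{g\in\Waff}H_t(x,gy)=\int_\liea\gamma_t(x-z)\,d\bar\nu^y_t(z),\qquad\bar\nu_t^y=\sum_{g\in\Waff}\nu_t^{gy}\ge0 .
\]
\end{Thm}

\begin{proof}
The last two expressions agree by \eqref{mixture}. Call their value $S(x,y)\in(0,\infty]$. It is symmetric and $\Waff$-invariant in each variable. Since $LR_\lambda=L_mR_\lambda$, Theorem \ref{positive}(b) and \eqref{jacobi} give
\[
\int_{A_0}S(x,y)R_\lambda(y)w_m(y)\,dy=e^{tL}R_\lambda(x)=e^{-t\ip{\lambda}{\lambda+2\rho}}R_\lambda(x).
\]
The kernel $\Gamma_m$ has the same integrals, and the $R_\lambda$ span a dense subspace of $C(A_0)$. So, for each $x$, we have $S(x,\cdot)=\Gamma_m(x,\cdot,t)$ almost everywhere. The function $y\mapsto e^{|y|^2/4t}S(y,x)$ is the Laplace transform of a positive measure, hence convex. Being finite almost everywhere, it is finite and continuous. The identity therefore holds everywhere.
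\end{proof}

\begin{Cor}\label{harnack}
Let $h$ be one of the functions $H_t(\cdot,y)$ and $\Gamma_m(\cdot,y,t)$, with $y\in\liea$. Then for all $x,v\in\liea$,
\[
\operatorname{Hess}\log h(x)\ge-\frac1{2t}\,\mathrm{Id},\qquad|h(x+iv)|\le e^{|v|^2/4t}\,h(x).
\]
In particular, $\Gamma_m(x,0,t)\ge e^{-|x|^2/4t}\,\Gamma_m(0,0,t)$. For bounded measurable $f\ge0$ and $p>1$,
\[
\bigl(e^{tL}f(x)\bigr)^p\le\exp\Bigl(\frac{p\,|x-x'|^2}{4(p-1)t}\Bigr)\,e^{tL}(f^p)(x')\qquad(x,x'\in\liea).
\]
\end{Cor}

\begin{proof}
The function $e^{|x|^2/4t}h(x)$ is the Laplace transform of a positive measure, so it is log-convex. The second inequality follows from $|\gamma_t(x+iv)|=e^{|v|^2/4t}\gamma_t(x)$. The third follows from the first, because the gradient of the $W$-invariant function $\Gamma_m(\cdot,0,t)$ vanishes at $0$. For the last one, H\"older's inequality bounds $(\gamma_t*V_tf(x))^p$ by the stated factor times $\gamma_t*(V_tf)^p(x')$, and $(V_tf)^p\le V_t(f^p)$.
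\end{proof}

On compact symmetric spaces, the first and the last inequality are instances of those of Hamilton \cite{Ham} and Wang \cite{Wang}. Here they hold for all multiplicities, and also in the presence of jumps.

By Theorem \ref{positive}(c) and \cite[Chapter 4]{EK86}, $L$ generates a conservative Markov process $(X_t)$ on $\liea$ with c\`adl\`ag paths and any starting point. We call it the \emph{affine Dunkl process}. Its long-time behaviour is described by
\[
p_t(x)=(2\pi)^{-q}\int_\liea e^{-t\theta_\eta}e_\eta(x)\,d\eta .
\]
This is the density of a L\'evy process, the sum of a Brownian motion and independent Cauchy processes in the directions of the roots.

\begin{Thm}\label{levy}
For all $x\in\liea$, $t>0$ and $\eta\in\Omega$,
\begin{equation}\label{exact}
\mathbb E_x\,e^{i\ip{\eta}{X_t-x}}=e^{-t\theta_\eta}.
\end{equation}
With $\theta_*=\min_{\eta\notin\Omega}\theta_\eta>0$, there is a constant $C$ such that
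\[
\sup_{x,y\in\liea}\bigl|H_t(x,y)-r_*\,p_t(x-y)\bigr|\le Ce^{-\theta_*t}\qquad(t\ge1).
\]
As $N\to\infty$, the finite-dimensional distributions of $X_{Nt}/N$ converge to those of the Cauchy process with exponent $\sum_{\alpha\in\Sigma^+}m_\alpha|\ip{\alpha}{\eta}|$.
\end{Thm}

\begin{proof}
For $\eta\in\Omega$ we have $Le_\eta=-\theta_\eta e_\eta$ by \eqref{Le}. So \eqref{exact} follows from Theorem \ref{positive}(b). By Theorem \ref{eigen}(d), the integrals defining $H_t(x,y)$ and $r_*p_t(x-y)$ have the same integrand on $\Omega$. The remaining parts are bounded by
\[
(2\pi)^{-q}e^{-(t-1)\theta_*}\int_\liea e^{-\theta_\mu}\bigl(r(\mu)+r_*\bigr)\,d\mu .
\]
Finally, let $0=t_0<\dots<t_l$. The Markov property and \eqref{exact} give, for large $N$,
\[
\mathbb E_x\exp\Bigl(\frac iN\sum_{j=1}^l\ip{\eta_j}{X_{Nt_j}-X_{Nt_{j-1}}}\Bigr)=\exp\Bigl(-\sum_{j=1}^l(t_j-t_{j-1})\,N\theta_{\eta_j/N}\Bigr),
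\]
and $N\theta_{\eta/N}$ tends to the stated exponent.
\end{proof}

\section{The Segal-Bargmann transform and the Dunkl kernel}\label{sec_SB}

Fix $t>0$. For $f\in L^2(\liea,w_m)$, the function $e^{tL}f$ extends to the entire function
\[
z\mapsto\int_\liea e^{-t\theta_\mu}\widehat f(\mu)E_\mu(z)\,d\sigma(\mu)=\int_\liea H_t(z,y)f(y)w_m(y)\,dy .
\]
This map is injective. As in \cite{Hall} and \cite{RR}, we call it the \emph{Segal-Bargmann transform}, and we give its image $\mathcal H_t$ the norm which makes it unitary. Evaluation at $z$ is the inner product of $f$ with the \emph{coherent state} $H_t(\cdot,\overline z)$. By Theorem \ref{plancherel}, $\mathcal H_t$ has the reproducing kernel $H_{2t}(z,\overline{z'})$. Corollary \ref{harnack} gives the pointwise bound
\[
|e^{tL}f(x+iv)|\le e^{|v|^2/4t}\,e^{tL}|f|(x).
\]

Classical coherent states are the eigenvectors of the annihilation operators. We show that the same is true here, with the operators $x_j+2tT_j$. Recall the space $\B^\infty$ from the proof of Theorem \ref{positive}. It is stable under multiplication by $x_j$.

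\begin{La}\label{heisenberg}
For $f\in\B^\infty$ and all $\tau\in\RR$,
\[
e^{\tau L}(x_jf)=(x_j+2\tau T_j)\,e^{\tau L}f .
\]
\end{La}

\begin{proof}
Let $\eta$ vary in one cell. By \eqref{gauge}, $e_\eta=\sum_\lambda b_\lambda E_{\eta+\lambda}$, where the sum runs over a finite subset of $2Q$ and the $b_\lambda$ are constant. Hence
\[
\Phi_\tau(\eta,\cdot)=\sum_\lambda b_\lambda\,e^{-\tau\theta_{\eta+\lambda}}E_{\eta+\lambda}.
\]
Inside a cell we have $\partial_{\mu_j}E_\mu=ix_jE_\mu$ and $\partial_{\mu_j}\theta_\mu=2\widetilde\mu_j$. Since $T_jE_\mu=i\widetilde\mu_jE_\mu$, this gives
\[
\partial_{\eta_j}\Phi_\tau=i\,(x_j+2\tau T_j)\,\Phi_\tau
\]
on the regular set. The function $\Phi_\tau(\cdot,x)$ is smooth up to the boundary of each cell and continuous across the walls. So the formula holds in the sense of distributions in $\eta$. If $f$ has the density $\varphi$ in \eqref{fourier}, then $x_jf$ has the density $i\partial_j\varphi$. The claim follows from \eqref{Phi} by integration by parts.
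\end{proof}

As $T_j$ commutes with $e^{tL}$ on $\B$, the lemma says that the Segal-Bargmann transform carries $x_j-2tT_j$ on $\B^\infty$ into multiplication by $z_j$.

\begin{Thm}\label{kernel}
Let $t>0$ and $y\in\liea_\CC$. The solutions $\psi\in\D$ of the system
\begin{equation}\label{system}
2t\,T_\xi\psi(x)=\ip{y-x}{\xi}\,\psi(x)\qquad(\xi\in\liea)
\end{equation}
form a one-dimensional space, which is spanned by $H_t(\cdot,y)$.
\end{Thm}

\begin{proof}
Expand each $E_\mu$ in the definition of $H_t(\cdot,y)$ into exponentials. By Theorem \ref{eigen}, the density of $H_t(\cdot,y)$ in \eqref{fourier} is at most
\[
C\sum_{\mu\in\eta+2Q,\ |\mu|\ge|\eta|}r(\mu)\,e^{-t|\mu|^2+|\mu||\operatorname{Im}y|}\le C'e^{-t|\eta|^2/2}.
\]
So $H_t(\cdot,y)\in\D$, and the truncations of the integral to $|\mu|\le R$ converge in $\D$. Consequently,
\[
T_j^xH_t(x,y)=\int_\liea i\widetilde\mu_j\,e^{-t\theta_\mu}E_\mu(x)E_\mu(-y)\,d\sigma(\mu).
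\]
This function is entire in $y$ and bounded for real $y$. Lemma \ref{heisenberg} with $\tau=t$ now reads
\[
\int_\liea\bigl(y_j-x_j-2tT^x_j\bigr)H_t(x,y)\;f(y)w_m(y)\,dy=0\qquad(f\in\B^\infty).
\]
Since $\B^\infty$ is dense in the Schwartz space, $H_t(\cdot,y)$ solves \eqref{system} for real $y$. By analytic continuation it does so for all $y\in\liea_\CC$.

Conversely, let $\psi\in\D$ solve \eqref{system}, and put
\[
\ell(f)=\int_\liea(e^{-tL}f)\,\psi\,w_m\,dx\qquad(f\in\B).
\]
The operators $T_j$ are real and skew-symmetric. So Lemma \ref{heisenberg} with $\tau=-t$ gives, for $f\in\B^\infty$,
\[
\ell(x_jf)=\int_\liea(e^{-tL}f)\,(x_j+2tT_j)\psi\;w_m\,dx=y_j\,\ell(f).
\]
On each $\B_R$, the functional $\ell$ is continuous for the norm of $L^2(\liea,dx)$. Hence $\ell(f)=\int\varphi\,h\,d\eta$ for some $h\in L^2_{\rm loc}(\liea)$, and the last identity means that $\partial_jh=iy_jh$ as distributions. Therefore $h(\eta)=c\,e^{i\ip{\eta}{y}}$, that is, $\ell(f)=c\,f(y)$ on $\B$.

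For $\psi=H_t(\cdot,y)$ we have $\ell(f)=(e^{tL}e^{-tL}f)(y)=f(y)$. In particular, this solution is not zero. Since $e^{-tL}\B=\B$ is dense in $L^2(\liea,w_m)$, it follows that every solution equals $c\,H_t(\cdot,y)$ for some $c\in\CC$.
\end{proof}

To compare this with the finite theory, let $\Waff$ act on functions at the level $1/2t$:
\[
\widehat s_af(x)=e^{(|x|^2-|s_ax|^2)/4t}f(s_ax).
\]
This is how the affine Weyl group acts on those functions on the Cartan subalgebra of an affine Kac-Moody algebra which are exponential in the central direction. Dunkl's formula for the real roots then gives the operators
\[
\widehat T_\xi=\partial_\xi+\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\ip{\alpha}{\xi}\sum_n\frac{1-\widehat s_a}{a}
=e^{|x|^2/4t}\Bigl(T_\xi+\frac{\ip{x}{\xi}}{2t}\Bigr)e^{-|x|^2/4t}.
\]
Theorems \ref{kernel} and \ref{positive} thus take the following form, which is the affine counterpart of the results of \cite{Op93}, \cite{Ro98} and \cite{Ro99}.

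\begin{Thm}
For every $y\in\liea_\CC$, the eigenvalue problem
\[
\widehat T_\xi F=\frac{\ip{y}{\xi}}{2t}\,F\qquad(\xi\in\liea)
\]
has a one-dimensional space of solutions in $e^{|x|^2/4t}\D$. It is spanned by $\mathcal E_t(\cdot,y)$, where
\[
\mathcal E_t(x,y)=e^{(\ip{x}{x}+\ip{y}{y})/4t}\,H_t(x,y)
\]
is entire and symmetric. For every $y\in\liea$ there is a unique probability measure $\omega^y_t$ on $\liea$ such that
\[
\frac{\mathcal E_t(x,y)}{\mathcal E_t(0,y)}=\int_\liea e^{\ip{x}{z}/2t}\,d\omega^y_t(z)\qquad(x\in\liea_\CC),
\]
namely $d\omega^y_t(z)=\gamma_t(z)\,d\nu_t^y(z)/H_t(0,y)$.
\end{Thm}

\end{document}
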